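\documentclass[rmp]{revtex4}

\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\begin{document}

\title{How anomalous translocation ends}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The time a polymer spends in a membrane channel can be recorded molecule by
molecule, and the tail of its distribution carries information on the origin of
anomalous dynamics. Long-tailed trapping produces a power-law tail (R. Metzler and
J. Klafter, Biophys. J. {\bf 85}, 2776 (2003)). We treat the memory created by the
chain itself, in the standard model in which the translocation coordinate is a
fractional Brownian motion with variance $2Kt^{\alpha}$ and drift $vt^{\alpha}$.
For all $0<\alpha<1$, any bias and any starting point, we prove that the passage
time density is asymptotically a constant times
$t^{-(1-\alpha)^2/8}\exp(-\lambda t-m_{\alpha}v^2t^{\alpha}/2K)$, with an explicit
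$m_{\alpha}$. This sharpens the known exponential rate to a full asymptotic
equivalent. We also prove that the slowest events end on the cis and trans sides
with equal probability, however strong the bias.

Running title: Exact tails of anomalous passage times
\end{abstract}

\maketitle

Nucleic acids and proteins reach their place of action in the cell by threading
through narrow pores \cite{alberts}. In nanopore experiments each such event blocks
an ionic current, so that its duration can be measured for a single molecule
\cite{kasia}. The resulting histograms are commonly described by the first passage
of one coordinate, the length of chain which has arrived on the trans side. For
short chains this coordinate performs a biased Brownian motion \cite{lubensky}.
For long flexible chains it is subdiffusive \cite{chuang}.

Metzler and Klafter \cite{mk} showed that stalling events with a waiting time
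density $\sim t^{-1-\alpha}$ lead to a passage time density with the same tail,
with or without bias. They suggested that the subdiffusion of long chains might be
described in the same way, an approach pursued in \cite{dubbeldam}. Simulations,
however, found a Gaussian coordinate and an exponential tail
\cite{kantor,chatelain}, and chain memory is now usually modelled by fractional
Brownian motion (FBM) \cite{zoia,panja}. A Fokker-Planck treatment of this model
gave a third answer, a stretched exponential \cite{dubbeldam1}. Expansions to first
order around Brownian motion are available for an interval \cite{wiese} and for one
boundary with drift \cite{arutkin}.

On the rigorous side, Li and Linde \cite{lilinde} proved that the logarithm of the
probability for FBM to stay in an interval is asymptotically linear in time. Sharp
asymptotics have since been found when the walls are replaced by a bound on the
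$L^2$ norm \cite{chigansky}, and very recently for a single wall without drift
\cite{monch,hashorva}. For two walls, the situation of a chain which may either
pass or retract, we know of no result beyond the logarithmic one. In this note we
determine the tail in that case up to a factor $1+o(1)$, including the bias and the
side of exit.

Let the translocation coordinate be
\begin{equation}
\label{model}
X(t)=x_0+vt^{\alpha}+Y(t),\qquad
\langle Y(t)Y(s)\rangle=K\left(t^{\alpha}+s^{\alpha}-|t-s|^{\alpha}\right),
\end{equation}
where $Y$ is a centred Gaussian process. This is the solution of the overdamped
Langevin equation with friction kernel $\propto t^{-\alpha}$, thermal noise and a
constant force $k_BTv/K$. The event ends at the first time $\tau$ at which $X$
reaches $0$ (retraction) or $L$ (translocation), with $0<x_0<L$. We write $S(t)$ for
the probability that $\tau>t$, and $F=-dS/dt$ for the passage time density. The
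parts of $S$ belonging to an eventual exit at $L$ and at $0$ are $S_+$ and $S_-$.
In the Markov limit $\alpha=1$, the lowest mode of the Smoluchowski equation gives
\begin{equation}
\label{markov}
S(t)\sim{\rm const}\times\exp\left(-\frac{\pi^2Kt}{L^2}-\frac{v^2t}{4K}\right),
\qquad \frac{S_+(t)}{S_-(t)}\to e^{vL/2K}.
\end{equation}
Throughout, $\sim$ in a displayed formula means that the ratio of the two sides
tends to one.

Memory changes both statements. Our main result is that for every $0<\alpha<1$,
every real $v$ and every $0<x_0<L$,
\begin{equation}
\label{main}
S(t)\sim{\cal A}\,e^{v(L/2-x_0)/K}\,(\lambda t)^{-(1-\alpha)^2/8}
\exp\left(-\lambda t-\frac{m_{\alpha}v^2}{2K}\,t^{\alpha}\right)
\end{equation}
as $t\to\infty$. Here
\begin{equation}
\label{const}
m_{\alpha}=\frac{\Gamma\left(\frac{1+\alpha}{2}\right)
\Gamma\left(1-\frac{\alpha}{2}\right)}{2^{\alpha}\sqrt{\pi}},\qquad
\lambda=\kappa_{\alpha}\left(\frac{K}{L^2}\right)^{1/\alpha},
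\end{equation}
$\kappa_{\alpha}$ is the Li-Linde constant in the present units, and the amplitude
$0<{\cal A}<\infty$ depends only on $\alpha$ and $x_0/L$. Moreover,
\begin{equation}
\label{main1}
F(t)\sim\lambda S(t),\qquad S_+(t)\sim S_-(t)\sim\tfrac{1}{2}S(t),
\end{equation}
where $F$ is taken at the points of differentiability of $S$, that is, almost
everywhere. If retraction is ignored, as in the driven problem of \cite{mk}, the
chain starts at $0$ and only the boundary at $L$ remains. For $v>0$ the survival
probability $S_{\rm one}$ then obeys, for large $t$,
\begin{equation}
\label{one}
ct^{\alpha/(2+\alpha)}\le-\ln S_{\rm one}(t)-\frac{m_{\alpha}v^2}{2K}\,t^{\alpha}
\le Ct^{\alpha/(2+\alpha)}.
\end{equation}
Here and below, $c$ and $C$ are positive constants which do not depend on time and
may change from line to line.

We use the following standard properties of a centred Gaussian measure $\mu$
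\cite{bogachev}. It is log-concave, and it gives positive mass to balls around the
origin. For a symmetric convex set $E$, Anderson's inequality states that
$\mu(E+h)\le\mu(E)$, and the Cameron-Martin formula implies
$\mu(E+h)\ge e^{-\|h\|^2/2}\mu(E)$, with $\|h\|$ the Cameron-Martin norm. Two such
sets satisfy $\mu(E\cap E')\ge\mu(E)\mu(E')$ \cite{royen}. We also use that
$-\varepsilon^{2/\alpha}\ln{\rm Prob}(\sup_{[0,1]}|Y|<\varepsilon)$ has a positive
finite limit as $\varepsilon\to0$, and that the same holds for the
Riemann-Liouville process $R$ defined below \cite{lilinde}. Finally,
${\rm Prob}(\int_0^1|Y|<\varepsilon)\le\exp(-c\varepsilon^{-2/\alpha})$ for small
$\varepsilon$ \cite{lifshits}. We abbreviate
\[
a=(1-\alpha)/2,\qquad 0<a<1/2.
\]

We begin with the drift, which can be removed exactly. Let $\rho_t$ be the
probability measure on $(0,t)$ with density proportional to $[s(t-s)]^{a-1}$. Its
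potential $\int|s-s'|^{\alpha}\rho_t(ds')$ is constant for $0\le s\le t$, a
classical fact \cite{polya}. Indeed, Euler's integral gives
\[
\int_0^y(y-z)^{-2a}[z(1-z)]^{a-1}dz=B(a,1-2a)\,[y(1-y)]^{-a},
\]
which is symmetric under $y\to1-y$, so the two contributions to the derivative of
the potential cancel. Its value at $s=0$ is
$t^{\alpha}B(1-a,a)/B(a,a)=m_{\alpha}t^{\alpha}$. The weighted average
$\bar Y_t=\int Y\,d\rho_t$ therefore satisfies
$\langle Y(s)\bar Y_t\rangle=Ks^{\alpha}$ for $s\le t$, and
$\langle\bar Y_t^2\rangle=Km_{\alpha}t^{\alpha}$. By the Cameron-Martin formula,
for any event ${\cal E}$ determined by the path on $[0,t]$,
\begin{equation}
\label{tilt}
{\rm Prob}_v({\cal E})=e^{-m_{\alpha}v^2t^{\alpha}/2K}
\left\langle e^{v(\bar X_t-x_0)/K};{\cal E}\right\rangle_{v=0}.
\end{equation}
The semicolon restricts the average to the event, and $\bar X_t=\int X\,d\rho_t$.

This already gives (\ref{one}). We have to bound
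$J=\langle e^{v\bar Y_t/K};\,Y<L\mbox{ on }[0,t]\rangle$. Put
$h=t^{\alpha/(2+\alpha)}$. On the event in question $Y\le2L-|Y|$, and the density
of $\rho_t$ is at least $c/t$. By self-similarity,
\[
J\le C\left\langle\exp\left(-ct^{\alpha/2}\int_0^1|Y|\right)\right\rangle
\le Ce^{-ct^{\alpha/2}\varepsilon}+Ce^{-c\varepsilon^{-2/\alpha}},
\]
and $\varepsilon=h^{-\alpha/2}$ yields $J\le Ce^{-ch}$. For the opposite bound let
$\ell=h^{1/\alpha}$ and $y(s)=\langle Y(s)Y(\ell)\rangle/K$. This function lies
between $\min(s^{\alpha},h)$ and $2h$, and its squared Cameron-Martin norm is
$2h/K$. The condition $|Y+y|<L+\min(s^{\alpha},h)$ on $[0,t]$ forces $-L-3h<Y<L$.
Its probability is at least
\[
e^{-h/K}\,{\rm Prob}\big(|Y(s)|<L+s^{\alpha}\mbox{ for all }s\ge0\big)\,
{\rm Prob}\big(|Y|<h\mbox{ on }[0,t]\big).
\]
The middle factor is positive, since $Y(s)/(L+s^{\alpha})$ is a centred Gaussian
element of $C_0[0,\infty)$. The last factor exceeds $e^{-Ch}$, since
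$th^{-2/\alpha}=h$. Hence $J\ge ce^{-Ch}$, and (\ref{one}) follows.

With both boundaries present, (\ref{tilt}) leaves us with the drift-free process.
We map $(0,L)$ to $(-1,1)$, call the starting point $x=2x_0/L-1$, and choose the
unit of time such that \cite{mvn}
\begin{equation}
\label{mvn}
Y(t)=\frac{1}{\Gamma(1-a)}\int_{-\infty}^t
\left[(t-s)^{-a}-(-s)_+^{-a}\right]dW(s),
\end{equation}
with $W$ a standard two-sided Brownian motion. The weight in (\ref{tilt}) becomes
$e^{b(\bar X_t-x)}$ with $b=vL/2K$. Denote by $I^{\mu}$ the Riemann-Liouville
integral of order $\mu$ from $0$. The noise at positive times contributes
$R=I^{1-a}\dot W$ to (\ref{mvn}), and $W=I^aR$.

Our plan is to prescribe the past of the process, prove that survival is then
asymptotically a pure exponential, and afterwards restore the thermal past. The
comparison of different pasts is modelled on Ruelle's and Walters' treatment of
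one-dimensional lattice systems \cite{ruelle,walters}, and the coupling on the
theory of quasi-stationary distributions \cite{champagnat}. Let us go through the
steps in turn.

(i) We first define the process with a prescribed past. A history $\omega$ is a
bounded continuous function on $(-\infty,0]$. For $M\ge1$, let $\Omega_M$ be the
set of histories with $|\omega|\le M$. Constants in steps (ii) to (vi) may depend
on $M$. Under the law $P_{\omega}$, with expectation $E_{\omega}$, we put
$X=\omega$ at negative times and $X=\Pi\omega+R$ at positive times, where
\begin{equation}
\label{pred}
\Pi\omega(t)=\frac{\sin\pi a}{\pi}\int_0^{\infty}\left(\frac{t}{u}\right)^{1-a}
\frac{\omega(-u)}{t+u}\,du
\end{equation}
is the known prediction formula for FBM \cite{nuzman}. The kernel is positive and
has unit mass. Thus $\Pi\omega$ is continuous, starts from $\omega(0)$, and obeys
$|\partial_t^j\Pi\omega|\le C_jt^{-j}\Pi|\omega|$. The substitution
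$z=(t-s)/(s+u)$ in $I^{1-a}$ shows that
\begin{equation}
\label{gom}
\Pi\omega=I^{1-a}g_{\omega},\qquad
g_{\omega}(s)=\frac{1-a}{\Gamma(a)}\int_0^{\infty}\omega(-u)(s+u)^{a-2}du.
\end{equation}
Applying $I^a$, which is injective, we see that $X$ is the unique continuous
extension of $\omega$ with
\[
W(t)-W(t')=\frac{1}{\Gamma(a)}\int_{-\infty}^{t}
\left[(t-y)^{a-1}-(t'-y)_+^{a-1}\right]X(y)\,dy,\qquad 0\le t'\le t.
\]
This equation is invariant under time shifts. Hence the running history
$\theta_tX=X(t+\cdot)|_{(-\infty,0]}$ is a Markov process.

Write $u_t(\omega)=P_{\omega}(\tau>t)$, and $q(t)=u_t(0)$ for the flat history
$\omega=0$. Anderson's inequality and the Markov property give
\begin{equation}
\label{sub}
u_t(\omega)\le q(t),\qquad q(t+s)\le q(t)q(s).
\end{equation}
By self-similarity $q(t)=\Psi(t^{-\alpha/2})$, where
$\Psi(\varepsilon)={\rm Prob}(\sup_{[0,1]}|R|<\varepsilon)$. Therefore
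$\lambda=-\lim t^{-1}\ln q(t)$ is positive and finite, and $q(t)\ge e^{-\lambda t}$
by (\ref{sub}). Since $\ln\Psi$ is concave, $\Psi$ is continuous, and for
$\varepsilon'>\varepsilon$,
\[
\ln\Psi(\varepsilon')-\ln\Psi(\varepsilon)\le
2(\varepsilon'/\varepsilon-1)\,|\ln\Psi(\varepsilon/2)|.
\]
With $\varepsilon=t^{-\alpha/2}$ and $\varepsilon'=(t-1)^{-\alpha/2}$ the right
side stays bounded for large $t$. Consequently
\begin{equation}
\label{step}
q(t-1)\le Cq(t),\qquad t\ge1.
\end{equation}

(ii) The central observation is that confinement bounds stochastic integrals path
by path. If $|R|\le M$ on $[0,t]$, then $W=I^aR$ obeys
$|W(s)|\le Ms^a/\Gamma(1+a)$, which is much smaller than the typical $s^{1/2}$. Let
$g$ be locally absolutely continuous on $[0,\infty)$ and vanish at infinity.
Integration by parts, together with $y^a|g(y)|\le\int_y^{\infty}s^a|g'|\,ds$, gives
\begin{equation}
\label{key}
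\left|\int_n^tg\,dW\right|\le\frac{2M}{\Gamma(1+a)}\int_n^{\infty}s^a|g'(s)|\,ds,
\qquad 0\le n\le t.
\end{equation}

Suppose now that $\omega,\omega'\in\Omega_M$ agree on $[-r,0]$, with $r\ge1$. Then
$g=g_{\omega-\omega'}$ satisfies $|g|\le C(r+s)^{a-1}$ and $|g'|\le C(r+s)^{a-2}$.
Both $\int_0^{\infty}g^2$ and $\int_0^{\infty}s^a|g'|$ are thus at most
$Cr^{-\alpha}$. On $[0,t]$ the density of $P_{\omega}$ with respect to
$P_{\omega'}$ is $\exp(\int_0^tg\,dW-\frac12\int_0^tg^2)$. By (\ref{key}),
\begin{equation}
\label{dist}
P_{\omega}({\cal E})\le e^{Cr^{-\alpha}}P_{\omega'}({\cal E})
\end{equation}
for every event ${\cal E}$ of the path on $[0,t]$ which implies $|X|\le M$ there.
The constant does not depend on $t$.

(iii) Next we compare nearly flat histories with the flat one. Let $B_{\eta}$ be
the set of $\omega\in\Omega_M$ with $|\omega|\le\eta$ on $[-1/\eta,0]$. We claim
that, as $\eta\to0$,
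\begin{equation}
\label{flat}
|P_{\omega}({\cal E},\tau>t)-P_0({\cal E},\tau>t)|=o(1)\,q(t),
\end{equation}
uniformly in $\omega\in B_{\eta}$, in $t\ge2$, and in events ${\cal E}$ of the path
on $[1,t]$.

Take a smooth $0\le\chi\le1$ which vanishes on $[0,1/2]$ and equals one on
$[1,\infty)$. Let $\bar\omega$ equal $\omega$ at negative times and
$(1-\chi)\Pi\omega$ at positive times. By (\ref{pred}), $\Pi|\omega|\le\eta'$ on
$[0,2]$, where $\eta'=\eta+C\eta^{1-a}$. We have $\chi\Pi\omega=I^{1-a}g$ with
$g=I^a(\chi\Pi\omega)'$, so that $|g|+|g'|\le C\eta'$ on $[0,2]$. For $s\ge2$,
equation (\ref{gom}) gives
\[
g(s)=\frac{1-a}{\Gamma(a)}\int_{-\infty}^1(s-y)^{a-2}\bar\omega(y)\,dy.
\]
Hence $|g^{(j)}(s)|\le C\eta's^{a-1-j}+C(s+1/\eta)^{a-1-j}$ for $j=0,1$. It follows
that $\int_0^{\infty}g^2$ and $\int_0^{\infty}s^a|g'|$ tend to zero with $\eta$.

Absorbing $\chi\Pi\omega$ into $R$, we find
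\[
P_{\omega}({\cal E},\tau>t)=E_0\left[e^{\int_0^tg\,dW-\frac12\int_0^tg^2};\,
{\cal E},\ |R+\bar\omega|<1\mbox{ on }[0,t]\right].
\]
By (\ref{key}) the exponential is $1+o(1)$ on this event, whose probability is at
most $q(t-1)$. Omitting $\bar\omega$ changes the event only if $\sup_{[0,1]}|R|$
is within $\eta'$ of one and $|R|<1$ on $[1,t]$. By the continuity of $\Psi$, the
Markov property and (\ref{sub}), this has probability $o(1)q(t-1)$. With
(\ref{step}) we arrive at (\ref{flat}).

(iv) We can now show that $q$ is exponential up to constants. For $0<\beta<1/2$,
let $G_{\beta}$ be the set of $\omega\in\Omega_M$ with $|\omega|\le1-\beta$ on
$[-\beta,0]$. Under $P_{\omega}$, the density of $X(1)$ is bounded and the
oscillation of $X$ on $[1-\beta,1]$ tends to zero in probability as $\beta\to0$,
both uniformly on $\Omega_M$. Therefore
\begin{equation}
\label{bad}
p(\beta)=\sup_{\omega\in\Omega_M}P_{\omega}(\tau>1,\ \theta_1X\notin G_{\beta})
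\to0.
\end{equation}

From $G_{\beta}$ the process can reach $B_{\eta}$ in the time $r=1+1/\eta$:
\begin{equation}
\label{reach}
P_{\omega}(\tau>r,\ \theta_rX\in B_{\eta})\ge c_{\beta,\eta}>0,\qquad
\omega\in G_{\beta}.
\end{equation}
To see this, use (\ref{pred}) to find $t_{\beta}\le1$ such that
$|\Pi\omega|\le1-\beta/2$ on $[0,t_{\beta}]$ for all $\omega\in G_{\beta}$. The
event in (\ref{reach}) occurs if
$|R(t)+\chi(t/t_{\beta})\Pi\omega(t)|<\min(\beta/2,\eta)$ on $[0,r]$. This is a
ball shifted by a function of uniformly bounded Cameron-Martin norm, which proves
(\ref{reach}).

Choose $\eta$ so small that (\ref{flat}) gives $u_s\ge q(s)/2$ on $B_{\eta}$ for
$s\ge2$. Then (\ref{reach}) and the monotonicity of $u_s$ and $q(s)$ imply
\begin{equation}
\label{good}
u_s(\omega)\ge c_{\beta}\,q(s),\qquad\omega\in G_{\beta},\ s\ge0.
\end{equation}
For $t\ge1$ and a sufficiently small fixed $\beta$, it follows from (\ref{step}),
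(\ref{bad}) and (\ref{good}) that
\[
q(t+s)\ge c_{\beta}\,q(s)\,[q(t)-p(\beta)q(t-1)]\ge c\,q(t)q(s).
\]
Thus $cq$ is supermultiplicative, and
\begin{equation}
\label{two}
e^{-\lambda t}\le q(t)\le Ce^{-\lambda t}.
\end{equation}

(v) Surviving paths forget their history. Let $P^t_{\omega}$ and $E^t_{\omega}$
refer to the law conditioned on $\tau>t$. We claim that there are numbers
$\varepsilon_n\to0$ such that
\begin{equation}
\label{mix}
\left|E_{\omega}[f;\tau>t]-u_t(\omega)E_0^tf\right|\le\varepsilon_nq(t)
\end{equation}
for all $\omega\in\Omega_M$, all $t\ge n$, and all functions $|f|\le1$ of the path
on $[n,t]$.

Fix $\varepsilon\in(0,1)$. If $u_t(\omega)<\varepsilon q(t)$, the left side is at
most $2\varepsilon q(t)$. Otherwise, run two independent copies with the laws
$P^t_{\omega}$ and $P^t_0$. Given its path up to time $s$, each copy continues
with the law $P^{t-s}_{\theta_sX}$. By (\ref{flat}) we can choose $\eta$ such that,
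for $\omega'\in B_{\eta}$ and $s\ge2$, we have $u_s(\omega')\ge q(s)/2$, and the
laws of the path on $[1,s]$ under $P^s_{\omega'}$ and $P^s_0$ are within
$\varepsilon/4$ in total variation.

Inspect the copies at the times $jr$, $j=1,\dots,N$, where $r=1+1/\eta$ and
$t\ge n=(N+1)r+2$. By (\ref{bad}) and (\ref{two}), a given copy is outside
$G_{\beta}$ at time $jr$ with probability at most
\[
\frac{q(jr-1)\,p(\beta)\,q(t-jr)}{\varepsilon q(t)}\le
\frac{Cp(\beta)}{\varepsilon}.
\]
By Markov's inequality we can fix $\beta$, independently of $N$, such that with
probability at least $1-\varepsilon/4$ both copies are in $G_{\beta}$ at $N/2$ or
more inspections. After each such inspection, (\ref{reach}) shows that each copy is
in $B_{\eta}$ a time $r$ later with conditional probability at least
$c_{\beta,\eta}/2$. Choose $N$ with
$(1-c_{\beta,\eta}^2/4)^{N/2}\le\varepsilon/4$. Then, with probability at least
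$1-\varepsilon/2$, both copies are in $B_{\eta}$ at a common multiple of $r$ not
exceeding $(N+1)r$. Given the first such time, their laws on $[n,t]$ are within
$\varepsilon/2$. The total variation distance on $[n,t]$ is therefore at most
$\varepsilon$, and (\ref{mix}) follows.

(vi) We draw three consequences. Call $\phi:\Omega_M\to[0,1]$ nearly local if
$|\phi(\omega)-\phi(\omega')|\le Cr^{-\alpha}$ whenever $\omega$ and $\omega'$
agree on $[-r,0]$, $r\ge1$. Let $\Phi$ be a function of the path on $[0,s]$ with
$|\Phi|\le1$. Approximate $\phi(\theta_tX)$ by a function of the path on
$[(s+t)/2,t]$, and apply (\ref{mix}) to the history $\theta_sX$. This gives
\begin{equation}
\label{loc}
E_{\omega}[\Phi\,\phi(\theta_tX);\tau>t]=E_{\omega}[\Phi;\tau>t]\;
E_0^{t-s}\phi(\theta_{t-s}X)+o(e^{-\lambda t})
\end{equation}
as $t-s\to\infty$. The error is uniform in $s$, $\omega$ and $\Phi$, and in all
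$\phi$ with the same constant $C$.

By (\ref{dist}), the functions $\phi=u_{t'}/q(t')$ are nearly local, uniformly in
$t'$. For them
\[
E_0^t\phi(\theta_tX)=\frac{q(t+t')}{q(t)q(t')}\equiv Q(t,t'),
\]
which is bounded away from zero by (\ref{two}). Equation (\ref{loc}) with
$\omega=0$ and $\Phi=1$ says that $Q$ is Cauchy in $t$, uniformly in $t'$. Being
symmetric, $Q$ has a limit $Q_{\infty}>0$ as both arguments tend to infinity. The
bounded function $j(t)=\ln[Q_{\infty}e^{\lambda t}q(t)]$ then obeys
$j(2t)-2j(t)\to0$. Hence $2\limsup|j|\le\limsup|j|$, that is, $j\to0$. With general
$\omega$, $s=0$ and $\Phi=1$, equation (\ref{loc}) says that $u_t(\omega)/q(t)$ is
Cauchy. Our first consequence is thus
\begin{equation}
\label{pure}
e^{\lambda t}u_t(\omega)\to U(\omega).
\end{equation}
The limit is positive if $|\omega(0)|<1$, because such a history lies in some
$G_{\beta}$.

Second, let $\Phi$ be a function of the path on $[0,n]$ which is bounded on
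$\{\tau>n\}$. The Markov property and dominated convergence give
\begin{equation}
\label{weight}
e^{\lambda t}E_{\omega}[\Phi;\tau>t]\to
e^{\lambda n}E_{\omega}[\Phi\,U(\theta_nX);\tau>n].
\end{equation}

Third, $X$ has mean zero under $P_0^t$ by reflection symmetry. Applying
(\ref{mix}) at time $y$, we get
$|E_{\omega}[X(y)X(y');\tau>t]|\le C\varepsilon_ne^{-\lambda t}$ for
$y+n\le y'\le t$. The $\rho_t\otimes\rho_t$ measure of the strip $|y-y'|<n$ tends
to zero as $t\to\infty$. So, for each fixed $s\ge0$,
\begin{equation}
\label{lln}
e^{\lambda t}E_{\omega}\left[\left(\int_0^tX\,d\rho_{t+s}\right)^2;\tau>t\right]
\to0.
\end{equation}

(vii) We now restore the thermal past. Split the noise in (\ref{mvn}) at the times
$-1$ and $0$. Let $\tilde R$ be the Riemann-Liouville process started at time
$-1$, and zero before. The noise after time $-1$ contributes
$\tilde R(t)-\tilde R(0)$ to $Y(t)$. By the Markov property of step (i), this
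contribution plus $x$ equals $\Pi\omega+R$, with the random history
$\omega=x+\theta_0\tilde R-\tilde R(0)$. This history is bounded and has
$\omega(0)=x$. The remaining noise contributes the independent process
\[
V(t)=\frac{1}{\Gamma(1-a)}\int_1^{\infty}\left[(t+u)^{-a}-u^{-a}\right]\xi(u)\,du,
\]
where $\xi$ is a white noise. Euler's integral
$\int_0^t(t-s)^{-a}s^{a-1}(s+u)^{-1}ds=\pi u^{a-1}(t+u)^{-a}/\sin\pi a$ yields
\[
u^{-a}-(t+u)^{-a}=\int_0^t(t-s)^{-a}k(s,u)\,ds,\qquad
k(s,u)=\frac{\sin\pi a}{\pi}\,\frac{(s/u)^a}{s+u}.
\]
Let $A_t:L^2(1,\infty)\to L^2(0,t)$ be the Hilbert-Schmidt operator with kernel
$k$. Then $R+V=I^{1-a}(\dot W-A_t\xi)$ on $[0,t]$. Average the Cameron-Martin
density of this shift over $\xi$, which is a Gaussian integral. Given $\omega$, the
law of $X$ on $[0,t]$ is found to have the density $D(t)^{-1/2}\Phi_t$ with respect
to $P_{\omega}$, where
\begin{equation}
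\label{dens}
D(t)=\det(1+A_t^*A_t),\qquad
\Phi_t=\exp\left(\tfrac12\big(z_t,(1+A_t^*A_t)^{-1}z_t\big)\right),\qquad
z_t(u)=\int_0^tk(s,u)\,dW(s).
\end{equation}

Since $a<1/2$, the integral $\int_0^{\infty}s^a|\partial_sk(s,u)|\,ds$ is finite.
By homogeneity it equals $Cu^{a-1}$, which belongs to $L^2(1,\infty)$. Fix
$\omega$ and $M$. On paths with $|X|\le M$ up to time $t$, the bound (\ref{key})
and dominated convergence show that $\|z_t\|\le C$, and that
$\|z_t-z_n\|\le\delta_n$ for $n\le t$, with $\delta_n\to0$. In particular
$1\le\Phi_t\le C$ on such paths.

The operator $A_{\infty}$ is bounded, as will be evident in step (viii), and
$(1+A_t^*A_t)^{-1}$ converges strongly to $(1+A_{\infty}^*A_{\infty})^{-1}$. Put
$\Phi^{(n)}=\exp(\frac12(z_n,(1+A_{\infty}^*A_{\infty})^{-1}z_n))$. For fixed
$s\ge0$,
\begin{equation}
\label{approx}
\lim_{n\to\infty}\limsup_{t\to\infty}e^{\lambda t}
E_{\omega}\left[|\Phi_{t+s}-\Phi^{(n)}|;\,\tau>t,\ |X|\le M\mbox{ on }[0,t+s]\right]
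=0.
\end{equation}
Indeed, replacing $z_{t+s}$ by $z_n$ costs $C\delta_n$. The remaining difference
$\Delta_t$ depends only on the path up to time $n$, is bounded on $\{\tau>n\}$, and
tends to zero pointwise. Its contribution is at most
$Ce^{\lambda n}E_{\omega}[\Delta_t;\tau>n]\to0$. Combining (\ref{approx}) with
(\ref{weight}), we conclude that
\begin{equation}
\label{ustar}
e^{\lambda t}E_{\omega}[\Phi_t;\tau>t]\to U^*(\omega)\ge U(\omega)>0.
\end{equation}

(viii) The algebraic factor in (\ref{main}) comes from the determinant. We show
that
\begin{equation}
\label{det}
D(t)\sim D_{\infty}t^{a^2},\qquad 0<D_{\infty}<\infty.
\end{equation}
The exponent $a^2$ is the one familiar from Toeplitz determinants with a
Fisher-Hartwig singularity \cite{fisher}. The unitary change of variables
$s=e^{\sigma}$, $u=e^{\sigma'}$ turns $A_t$ into a convolution operator, restricted
to the rows $\sigma\le\ell=\ln t$ and the columns $\sigma'\ge0$. Its kernel and the
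squared modulus of its Fourier transform are
\[
\tilde k(y)=\frac{\sin\pi a}{2\pi}\,\frac{e^{ay}}{\cosh(y/2)},\qquad
|\hat k(\nu)|^2=\frac{\sin^2\pi a}{\cosh^2\pi\nu-\sin^2\pi a}.
\]

Let $\tilde A$ be the same convolution with all rows, and with the columns
$0\le\sigma'\le\ell$. Both $A_t$ and $\tilde A$ arise from their common block by
adding rows or columns of squared Hilbert-Schmidt norm at most
$\int|y|\tilde k^2dy<\infty$. Such an addition raises $\ln\det(1+A^*A)$ by an
amount between zero and that squared norm. Now $\tilde A^*\tilde A$ is a
convolution on $[0,\ell]$ with an even, continuous, exponentially decaying kernel
and the symbol $|\hat k|^2\ge0$. For such operators the Kac-Akhiezer theorem
\cite{kac} states that $\ln\det(1+\tilde A^*\tilde A)$ equals $\ell$ times
$(2\pi)^{-1}\int\ln(1+|\hat k|^2)d\nu$, up to a bounded term. The coefficient is
\[
-\frac{1}{2\pi}\int_{-\infty}^{\infty}
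\ln\left(1-\frac{\sin^2\pi a}{\cosh^2\pi\nu}\right)d\nu=a^2,
\]
because it vanishes at $a=0$ and has the derivative
$\sin2\pi a\int d\nu/(\cosh2\pi\nu+\cos2\pi a)=2a$. Thus
$d(\ell)=\ln D(e^{\ell})-a^2\ell$ is bounded for $\ell\ge0$.

To see that $d$ converges, note that by translation invariance an increase of
$\ell$ by $h>0$ is the same as adding the columns $-h\le\sigma'\le0$. Let $Z$ be
the convolution with these columns and all rows. Then
$d(\ell+h)-d(\ell)=\ln\det(1+T_{\ell})-a^2h$, where the Schur complement is given
by
\[
(f,T_{\ell}f)=\sup\left\{2(g,Zf)-\|g\|^2-\|A_{\infty}^*g\|^2:\
g\in L^2(-\infty,\ell)\right\}.
\]
This is nondecreasing in $\ell$, and so is the increment $d(\ell+h)-d(\ell)$. A
positive increment would make $d$ unbounded. Hence $d$ is nonincreasing, and
(\ref{det}) follows.

(ix) We can now assemble (\ref{main}). By (\ref{tilt}) and (\ref{dens}),
\begin{equation}
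\label{exact}
S(t)=e^{-m_{\alpha}v^2t^{\alpha}/2K}\,e^{-bx}\,D(t)^{-1/2}
\left\langle E_{\omega}\left[\Phi_te^{b\bar X_t};\tau>t\right]\right\rangle,
\end{equation}
where the first factor is written in the original units and the outer average is
over $\omega$. On surviving paths $\Phi_t$ and $\bar X_t$ are bounded. By
(\ref{lln}) and (\ref{ustar}), the inner expectation times $e^{\lambda t}$ tends to
$U^*(\omega)$. Anderson's inequality for the centred process $R+V$ gives
\[
E_{\omega}[\Phi_t;\tau>t]\le E_0[\Phi_t;\tau>t]\le Ce^{-\lambda t},
\]
with $C$ independent of $\omega$. We may therefore take the limit under the outer
average. Since $-bx=v(L/2-x_0)/K$ and $a^2/2=(1-\alpha)^2/8$, we obtain
(\ref{main}) with
${\cal A}=\lambda^{a^2/2}D_{\infty}^{-1/2}\langle U^*(\omega)\rangle$, evaluated in
the rescaled units. The form of $\lambda$ in (\ref{const}) follows on returning to
the original units.

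(x) It remains to prove (\ref{main1}). Fix $s>0$ and $M>1$. Let
${\cal E}_t^{\pm}$ be the event that $t<\tau\le t+s$, that $X(\tau)=\pm1$, and that
$|X|\le M$ on $[0,t+s]$. On $\{\tau>t\}$ its conditional probability under
$P_{\omega}$, given the path up to $t$, is $\phi^{\pm}(\theta_tX)$, where
$\phi^{\pm}(\omega')=P_{\omega'}({\cal E}_0^{\pm})$. These functions are nearly
local by (\ref{dist}). On $\Omega_1$ their sum is at least $1-\delta$, with
\[
\delta=q(s)+{\rm Prob}\Big(\sup_{[0,s]}|R|>M-1\Big).
\]
By reflection symmetry $\phi^+$ and $\phi^-$ have the same mean when the flat
history is evolved under $P_0^{t}$, so each mean is at least $(1-\delta)/2$.

The probability of ${\cal E}_t^{\pm}$ is given by (\ref{exact}) at time $t+s$, with
${\cal E}_t^{\pm}$ in place of survival. The factor $e^{b\bar X_{t+s}}$ can be
dropped by (\ref{lln}), because $|X|\le M$ and $\rho_{t+s}([t,t+s])\to0$. Next we
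replace $\Phi_{t+s}$ by $\Phi^{(n)}$ using (\ref{approx}), apply (\ref{loc}), and
let $n\to\infty$. The result is
\[
\liminf_{t\to\infty}e^{\lambda t}
E_{\omega}\left[\Phi_{t+s}e^{b\bar X_{t+s}};{\cal E}_t^{\pm}\right]
\ge\frac{1-\delta}{2}\,U^*(\omega).
\]
As $(t+s)^{\alpha}-t^{\alpha}\to0$ and $D(t+s)/D(t)\to1$, Fatou's lemma gives
$\liminf S_{\pm}/S\ge(1-\delta)/2$. Taking first $s$ and then $M$ large makes
$\delta$ arbitrarily small. Since $S_++S_-=S$, both ratios tend to $1/2$.

For the density we return to the original units and define, for $p>0$ and real $w$,
\[
\Lambda(p,w)=-\ln{\rm Prob}\big(-px_0<Y(s)+ws^{\alpha}<p(L-x_0)
\mbox{ for }0\le s\le1\big).
\]
This function is finite by (\ref{tilt}) and convex by log-concavity.
Self-similarity gives $-\ln S(t)=\Lambda(t^{-\alpha/2},vt^{\alpha/2})$. Hence $S$
is locally Lipschitz for $t>0$, and the density $F$ exists. By (\ref{main}), the
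convex functions $\Lambda_t(p,w)=\Lambda(pt^{-\alpha/2},wt^{\alpha/2})/t$ converge
pointwise to $\lambda p^{-2/\alpha}$. When convex functions converge on an open set
to a differentiable limit, their directional derivatives converge too
\cite[Theorem 24.5]{rockafellar}. Therefore
\[
\frac{F(t)}{S(t)}=\frac{\alpha}{2}\left(v\partial_w-\partial_p\right)
\Lambda_t(1,v)\to\lambda,
\]
the derivative being understood as a one-sided directional one. This completes the
proof.

Each time-dependent factor in (\ref{main}) has its own origin. The exponential is
the cost of confinement. The stretched exponential is the cost of resisting the
force. It grows less than linearly, so that the bias does not shift the final decay
rate, in contrast to (\ref{markov}). The power law is the cost of keeping the
thermal past quiet on all scales between $1/\lambda$ and $t$, and by (\ref{pure})
it is absent for a prescribed bounded past. For the value $\alpha\simeq0.8$
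expected in two dimensions, its exponent is only $0.005$. This is compatible with
the purely exponential tail seen in \cite{chatelain}.

The equal splitting of late exits has a simple reason. For $\alpha=1$ the measure
$\rho_t$ degenerates into two point masses at $0$ and $t$, and the force in
(\ref{tilt}) acts on the final position. For $\alpha<1$ it is spread over the whole
event and couples only to a time average, which converges to the midpoint of the
chain. Likewise, $m_{\alpha}>1/2$ shows that the tail (\ref{one}) is not set by the
end point of the path alone. This differs from the superdiffusive case $\alpha>1$;
see equation (1.1) of \cite{hashorva} and the reference given there.

For $v=0$ and $x_0=L/2$, our result is a sharp small ball estimate in the supremum
norm. For a standard FBM $B_H$ with $H=\alpha/2<1/2$, it reads
\begin{equation}
\label{ball}
{\rm Prob}\Big(\sup_{[0,1]}|B_H|<\varepsilon\Big)\sim
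C_H\,\varepsilon^{(1-2H)^2/(8H)}\exp\left(-c_H\varepsilon^{-1/H}\right).
\end{equation}
As a consistency check, the power of $\varepsilon$ found for the $L^2$ norm in
\cite{chigansky} simplifies to $1/(2H)+(1-2H)^2/(8H)$, and thus contains the same
anomalous term.

Trapping may of course act in addition. As in \cite{mk}, let it be described by an
independent inverse stable clock of index $0<\gamma<1$. The observed passage time
then has the Laplace transform $\langle\exp(-\tau u^{\gamma})\rangle$, in rescaled
units. Since $\langle\tau\rangle$ is finite, the Tauberian theorem \cite{feller}
gives a survival probability $\langle\tau\rangle t^{-\gamma}/\Gamma(1-\gamma)$ at
long times. The power-law tail of \cite{mk} therefore measures the trapping index
$\gamma$, and not the exponent $\alpha\gamma$ of the mean squared displacement.

We have obtained the asymptotic form of the passage time distribution for
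translocation with Gaussian chain memory, together with its dependence on the bias
and the side of exit. We have not evaluated $\kappa_{\alpha}$ or ${\cal A}$ in
closed form, and the proof gives no rate of convergence. The comparison with
(\ref{markov}) shows that the approach to equal splitting cannot be expected to be
fast when $\alpha$ is close to one. The results concern the model (\ref{model}),
which assumes linear response and a memory without cutoff. For a real chain they
can apply only below its longest relaxation time. Within the model, the ratio of
the tails measured at two voltages is free of both unknown constants, and offers
the most direct test of (\ref{main}).

\end{document}
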